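\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Nrd}{Nrd}

\title{The Hasse principle for rational equivalence on homogeneous spaces with finite stabilizer}
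\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be an arbitrary finite group and $X$ a smooth compactification of $G\backslash\SL_r$. We prove that, over every number field containing enough roots of unity, a zero-cycle on $X$ is rationally equivalent to zero as soon as it is so at the places dividing the order of $G$. The Chow group of zero-cycles of degree $0$ then fits in a short exact sequence with finitely many local Chow groups and the dual of the unramified Brauer group. We deduce that every homogeneous space of $\SL_r$ satisfies the Hasse principle for rational equivalence over all sufficiently large number fields.

\medskip
Key words: zero-cycles, homogeneous spaces, Hasse principle, Brauer group, finite groups.
\end{abstract}

\section{Introduction}

Let $V$ be a homogeneous space of a connected linear group over a number field $k$, and let $X$ be a smooth compactification of $V$. The arithmetic reason for computing the unramified Brauer group $\Br X$, as Lucchini Arteche does in \cite{LA14,LA19} for finite stabilizers, is the expectation that it measures the gap between the global and the local arithmetic of $X$. For rational points, this was proved by Borovoi \cite{Bor} when the stabilizers are connected. For finite stabilizers in $\SL_r$, it was proved by Harpaz and Wittenberg \cite{HW20} in the supersolvable case and by Demeio \cite{Dem} in the solvable case. The general case contains the inverse Galois problem.

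For zero-cycles, the question is to describe the map
\[\CH_0(X)\longrightarrow\prod_v\CH_0(X_{k_v}).\]
Its \emph{image} is governed by $\Br X$ for all homogeneous spaces, by the main theorem of \cite{HW20}; see \cite{LW} for a refinement, and \cite{TX} for local-global principles over function fields. Its \emph{kernel} is of another nature, since to show that a cycle is trivial one has to produce curves over $k$ rather than points. The kernel is expected to be finite, cf.\ \cite{CT95}. It has been studied for rational surfaces by means of $K_2$ \cite{Bl,CTS,CT83,Sal}, but those methods concern cycles of codimension $2$. We know of no result in the literature on this kernel for a general finite stabilizer.

The purpose of this article is to show that it vanishes, for \emph{every} finite group $G$ and $V=G\backslash\SL_r$, as soon as $k$ contains the $N$-th roots of unity for an integer $N$ depending only on $G$ (Theorem \ref{main}). Combined with \cite{HW20} and \cite{LW}, this gives an exact sequence
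\[0\to A_0(X_k)\to\bigoplus_{v\mid\,|G|}A_0(X_{k_v})\to\Hom(B_0(G),\Q/\Z)\to0,\]
where $A_0$ denotes the classes of degree $0$ and $B_0(G)$ is the Bogomolov multiplier (Theorem \ref{sequence}). No solvability assumption is made.\\

The proof starts away from number fields. In Section \ref{cd1} we show that, for an $\ell$-group, $A_0(X)$ vanishes over fields of cohomological dimension $1$. The tool is the surjectivity of the reduced norm, used in a d\'evissage close to that of Izquierdo and Lucchini Arteche \cite{ILA}. Fields of cohomological dimension $1$ can be built by splitting Brauer classes generically, a construction going back to Merkurjev (cf.\ \cite{CTM}). We obtain in this way a tower of Severi--Brauer fibrations $T\to V$ such that every point which lifts to $T$ has trivial class.\\

Section \ref{hasse} contains the main theorem. Its proof consists in moving a locally trivial cycle until it lifts to $T$. We show, in order:
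\begin{itemize}
\item[\S\ref{deep}:] that a torsor has trivial class if it lifts to a suitable larger group with suitable cyclic decomposition groups, a condition borrowed from the method of Scholz and Reichardt;
\item[\S\ref{cancel}:] that a cycle whose bad localizations cancel each other is equivalent to one without bad localizations;
\item[\S\ref{recip}:] that the reciprocity law for Brauer classes is the only obstruction to making them cancel;
\item[\S\ref{end}:] how to iterate the last two steps along central extensions.
\end{itemize}
In \S\ref{recip} we use Salberger's approximation argument \cite{Sal}. The missing relations come from topology: every relation between tori in $H_2(G,\Z)$ is carried by a fibred $3$-manifold, whose monodromy can be realized as a Frobenius element. Related uses of $3$-manifolds are found in \cite{DT} and \cite{SW}.\\

Section \ref{appli} gives the applications. Two appendices contain the facts on towers and on branched covers that the proof requires.

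The result has limits. We do not settle the question on rational points for non-solvable groups. The integer $N$ is not explicit, and we do not determine the kernel over fields with few roots of unity. Nor do we compute the local groups $A_0(X_{k_v})$ for $v$ dividing $|G|$.

\section{Notation and conventions}\label{notation}

All fields have characteristic $0$, and $\Gamma_L$ is the absolute Galois group of $L$. Number fields are subfields of $\C$. When the base field contains $\mu_n$, we identify $\mu_n$ with $\Z/n$ by means of $e^{2\pi i/n}$, and $\kappa_a\colon\Gamma_L\to\Z/n$ is the Kummer character of $a\in L^*$. Our number fields will be totally imaginary, and ``place'' means finite place. A curve is smooth, projective and connected.

The letter $G$ denotes a finite group, of order $n>1$ unless it is the start of an induction. We identify $G$-torsors over a field $L$ with conjugacy classes of homomorphisms $\phi\colon\Gamma_L\to G$, and write $Y_\phi$ for the twist of a $G$-variety $Y$. We often use Krasner's lemma in the following form: in a family of finite \'etale schemes with $G$-torsors, parametrized by a variety over a local field, the isomorphism class is locally constant on the rational points.

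A \emph{cover} $(C,M,\Phi)$ over $L$ consists of a curve $C$ over $L$, a finite set $M$ of closed points and a $G$-torsor $\Phi$ on $C\smallsetminus M$. We write $\tilde C\to C$ for the corresponding branched covering. Suppose that $\mu_n\subset L$. For $m\in M$ we choose a geometric point $\tilde m$ of $\tilde C$ above $m$. Its stabilizer in $G$ is cyclic, with a canonical generator $\tau_m$. An element $g\in\Gamma_{L(m)}$ sends $\tilde m$ to $\tilde m\cdot\sigma_m(g)$, where $\sigma_m(g)\in G$ commutes with $\tau_m$ and is well defined modulo $\langle\tau_m\rangle$.

For commuting $\tau,\sigma\in G$, we write $\tau\wedge\sigma\in H_2(G,\Z)$ for the class of the corresponding torus. Suppose that $\mu_{n^2}\subset L$, let $\beta\in H^2(G,\Z/n)$, and let $\psi\colon\Gamma_L\to G$ commute with $\tau$. The K\"unneth formula gives, with a universal sign,
\begin{equation}\label{kunneth}
(\tau^{\kappa_a}\psi)^*\beta=\psi^*\beta\pm\kappa_a\cup\beta(\tau\wedge\psi).
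\end{equation}
Indeed, the remaining term comes from $H^2(\Z/n,\Z/n)$, and vanishes because $\kappa_a$ lifts to $\Z/n^2$. In particular $\phi^*\beta=0$ if $\phi$ has cyclic image.\\

Embed $G$ in $\SL_r(\Q)$ with $r\ge2$. Put $V=G\backslash\SL_r$ and let $X_G$ be a smooth projective compactification of $V$ over $\Q$. The orbits of $\SL_r(L)$ on $V(L)$ correspond to the $G$-torsors over $L$. As $\SL_r(L)$ is generated by elementary matrices, all points of the orbit of $\phi$ have the same class $[\phi]\in\CH_0(X_{G,L})$.

A \emph{pair} over $L$ is a finite field extension $L'/L$ together with a $G$-torsor $\phi$ over $L'$. Let $Z_G(L)$ be the free abelian group on the isomorphism classes of pairs. For a cover $(C,M,\Phi)$ and a divisor $D=\sum a_PP$ disjoint from $M$, put
\[\Phi(D)=\sum a_P\,(L(P),\Phi(P))\in Z_G(L).\]
Let $R_G(L)$ be the subgroup generated by the $\Phi(\dv f)$, for all covers over $L$ and all rational functions $f$ invertible along $M$. Both $Z_G(L)$ and $R_G(L)$ are functorial in $G$ and in $L$.

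\begin{lem}\label{presentation}
The map $(L',\phi)\mapsto N_{L'/L}[\phi]$ induces an isomorphism
\[Z_G(L)/R_G(L)\xrightarrow{\sim}\CH_0(X_{G,L}).\]
\end{lem}

\begin{proof}
Torsors under $\SL_r$ over semilocal rings are trivial. Hence, near the support of $\dv f$, the torsor $\Phi$ is induced by a morphism to $V$, and this morphism extends to $C\to X_{G,L}$. So the map kills $R_G(L)$.

Conversely, a closed point of $V_L$ defines a pair, and every pair arises from one. By the moving lemma \cite[Part I, II.3.5]{Lev}, the group $\CH_0(X_{G,L})$ is generated by the closed points of $V_L$, with relations given by the integral one-dimensional subschemes of $X_{G,L}\times\mathbb A^1$ which dominate $\mathbb A^1$ and whose fibres at $0$ and $1$ lie in $V_L$. The normalized completion of such a subscheme carries a cover, and the relation is $\Phi(\dv(x/(x-1)))$, with $x$ the coordinate on $\mathbb A^1$. This gives the inverse map.
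\end{proof}

Suppose that $\mu_n\subset L$ and that $\phi$ has abelian image, so that $\phi=\prod g_j^{\kappa_{a_j}}$ with commuting $g_j$. Replacing $a_j$ by $1+(a_j-1)x$ gives a cover of $\PP^1$ with fibres $1$ and $\phi$. Thus
\begin{equation}\label{abelian}
[\phi]=[1]\quad\text{if $\phi$ has abelian image and $\mu_n\subset L$.}
\end{equation}
This applies to every $\phi$ if $L\supset\mu_n$ is a local field of residue characteristic prime to $n$.

\section{Zero-cycles in cohomological dimension 1}\label{cd1}

\begin{thm}\label{thmcd1}
Let $G$ be an $\ell$-group and $L$ a field containing $\mu_\ell$, with $\cd_\ell L\le1$. Then $\deg\colon\CH_0(X_{G,L})\to\Z$ is bijective.
\end{thm}

\begin{proof}
We use induction on $|G|$, the trivial group being clear. Let $c\in G$ be central of order $\ell$ and put $\bar G=G/\langle c\rangle$. In this proof Kummer characters are taken modulo $\ell$. Every $\bar G$-torsor over a finite extension $L'$ of $L$ lifts to $G$. Two lifts have the form $\phi$ and $c^{\kappa_a}\phi$. They have the same class, being fibres of the torsor $c^{\kappa_x}\phi$ on $\mathbb G_{\mathrm m,L'}$. Lifting therefore defines a surjection
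\[s\colon Z_{\bar G}(L)\to\CH_0(X_{G,L})\]
which preserves degrees. It suffices to prove that $s(\bar\Phi(\dv f))=0$ for every $\bar G$-cover $(C,M,\bar\Phi)$ and every $f$ invertible along $M$.

Put $F=L(C)$. Let $A$ be the division algebra over $F$ whose class is the obstruction to lifting $\bar\Phi$ to $G$. Its degree is a power of $\ell$ and $\cd_\ell F\le2$, so $\Nrd\colon A^*\to F^*$ is surjective, by the theorem of Merkurjev and Suslin \cite[Theorem 24.8]{Sus}. Write $f=\Nrd y$.

We may assume that the reduced characteristic polynomial of $y$ is integral at each $m\in M$. Indeed, over the completion at $m$ the algebra $A$ is a matrix algebra over a division algebra. By Dieudonn\'e's theorem, $y$ is there a product of commutators times a matrix $\mathrm{diag}(y_m,1,\dots,1)$. As $\Nrd y_m=f$ is a unit, this matrix is integral. Approximate the entries of the commutators by elements of $A^*$, for all $m$ simultaneously, and divide $y$ by the resulting product of commutators.

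Let $F'$ be a maximal subfield of $A$ containing $y$, and $C'\to C$ the corresponding morphism of curves. Then $N_{F'/F}\,y=f$, and $y$ is invertible above $M$. Over $F'$ the torsor $\bar\Phi$ lifts to a $G$-torsor $\Phi$. At the points of $\dv y$, the inertia of $\Phi$ lies in $\langle c\rangle$. After twisting by $c^{\kappa_a}$ for a suitable $a\in F'^*$, it is trivial. If $P'$ is such a point and $P$ its image in $C$, the class of $(L(P'),\Phi(P'))$ is $[L(P'):L(P)]\,s(\bar\Phi(P))$. Hence $s(\bar\Phi(\dv f))$ is the class of $\Phi(\dv y)$, which is zero.
\end{proof}

\begin{defi}
Fix a prime $\ell$. An integral variety over a field $K$ is a \emph{tower} if its function field is obtained from $K$ by finitely many steps $F\subset F(R_{F'/F}B)$. Here $F'$ is a finite \'etale $F$-algebra, $B$ is a Severi--Brauer scheme over $F'$ whose class has $\ell$-power order, and $R_{F'/F}$ is Weil restriction.
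\end{defi}

Rational varieties are towers, and towers remain towers after extension of scalars.

\begin{cor}\label{tower}
Let $G$ be an $\ell$-group. There exist a field $k_0=\Q(\mu_{\ell^j})$ and a dominant morphism $T\to V_{k_0}$ of smooth integral varieties, whose generic fibre is a tower, with the following property. If $L\supset k_0$ is a field and $\phi$ is the torsor attached to the image of a point of $T(L)$, then $[\phi]=[1]$ in $\CH_0(X_{G,L})$.
\end{cor}

\begin{proof}
Let $F_0$ be the function field of $V$ over $\Q(\mu_{\ell^\infty})$ and $\eta$ the generic torsor over $F_0$. As $F_0$ is countable, there is a sequence $F_0\subset F_1\subset\cdots$ of steps as above in which every $\ell$-primary Brauer class over a finite extension of an $F_i$ is eventually killed. The union has $\cd_\ell\le1$. By Theorem \ref{thmcd1} we have $[\eta]=[1]$ over the union, hence over some $F_i$. This tower and this equality descend to some $k_0$. Let $T\to V_{k_0}$ be a smooth model of the tower. The assertion follows by specialization of rational equivalence \cite[\S20.3]{Ful}.
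\end{proof}

\section{The Hasse principle for rational equivalence}\label{hasse}

\begin{thm}\label{main}
Let $G$ be a finite group. There is an integer $N$, dividing a power of $|G|$, such that for every number field $k$ containing $\mu_N$ the map
\[A_0(X_{G,k})\longrightarrow\bigoplus_{v\mid\,|G|}A_0(X_{G,k_v})\]
is injective.
\end{thm}

Until the last paragraph of \S\ref{end}, all finite groups denoted by $G$ are $\ell$-groups.

\begin{defi}\label{admissible}
Let $E/k$ be a finite Galois extension of number fields. Let $S$ be a finite set of places of $k$, containing those which divide $\ell$ or ramify in $E$. A pair $(K,\phi)$ over $k_v$ is \emph{admissible} for $(E,S)$ if one of the following holds:
\begin{itemize}
\item[(a)] $v\notin S$ and $\phi$ is unramified;
\item[(b)] $\phi$ is trivial;
\item[(c)] $\phi$ has cyclic image and $E$ embeds in $K$ over $k$.
\end{itemize}
A pair $(K,\phi)$ over $k$ is \emph{admissible} if all its localizations $(K_w,\phi_w)$ are.
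\end{defi}

In all three cases the image of the local homomorphism is cyclic.

\subsection{Admissible torsors which lift far enough}\label{deep}

\begin{pro}\label{propdeep}
Let $G$ be an $\ell$-group. There exist a surjection of finite $\ell$-groups $\tilde G\to G$ and a power $N$ of $\ell$ such that, for every number field $k\supset\mu_N$, one can choose $(E,S)$ with the following property. If $(K,\tilde\phi)$ is an admissible pair over $k$ for the group $\tilde G$, then the induced $G$-torsor $\phi$ satisfies $[\phi]=[1]$ in $\CH_0(X_{G,K})$.
\end{pro}

\begin{proof}
Take $k_0$ and $T$ as in Corollary \ref{tower}. We shall enlarge $k_0$ inside $k_\infty=\Q(\mu_{\ell^\infty})$, a field with $\cd_\ell\le1$. Let $Y$ be a smooth projective $G$-equivariant compactification of $T\times_V\SL_r$. Every twist $Y_\phi$ over an extension of $k_0$ is a tower, since the twists of $\SL_r$ are rational. We use Proposition \ref{proptower} freely.

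\paragraph*{Step 1: a universal cohomology class.}
The variety $\bar Y=Y_{\bar\Q}$ is rationally connected. So it is simply connected, $\Br\bar Y$ is finite and $\Pic\bar Y$ is a lattice. Finite groups of automorphisms of this lattice have bounded order. There is therefore a power $e$ of $\ell$ which kills the $\ell$-primary part of $\Br Y_\phi/\Br K$, for all fields $K\supset k_0$ and all torsors $\phi$ over $K$.

Let $H$ be the finite \'etale $k_0$-scheme, with $G$-action, whose geometric points form the Galois module $H^2(\bar Y,\mu_e)$. We claim that for a suitable surjection of $\ell$-groups $\tilde G\to G$ there is, over $k_\infty$, an equivariant class
\[b\in H^2\bigl([(Y\times H)_{k_\infty}/\tilde G],\mu_e\bigr)\]
whose restriction to $\bar Y\times\{h\}$ is $h$, for every $h\in H(\bar\Q)$.

The components of this quotient stack correspond to the orbits of $\tilde G\times\Gamma_{k_\infty}$ on $H(\bar\Q)$. Let $\Pi_h$ be the stabilizer of $h$. Since $H^1(\bar Y,\mu_e)=0$, the Hochschild--Serre spectral sequence shows that the only obstruction to finding $b$ on the component of $h$ is a class in $H^3(\Pi_h,\mu_e)$. This class is compatible with inflation when $\tilde G$ grows. Let $\tilde G$ run through the finite quotients of a free pro-$\ell$ group $\mathcal F$ mapping onto $G$. The inverse limit of the groups $\Pi_h$ is an open subgroup of $\mathcal F\times\Gamma_{k_\infty}$, so it has $\cd_\ell\le2$. The finitely many obstructions thus vanish for $\tilde G$ large. This proves the claim, and we fix $\tilde G$ and $b$.

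\paragraph*{Step 2: choice of $N$, $E$ and $S$.}
The tower $Y$ has a point $y_0$ over $k_\infty$. The pull-back of $b$ to $\{y_0\}\times H_{k_\infty}$ is zero, since $\cd_\ell k_\infty\le1$. Put $\tilde n=|\tilde G|$. Enlarge $k_0=\Q(\mu_N)$ so that $\tilde n^2$ divides $N$, so that $y_0$ and $b$ are defined over $k_0$, and so that this vanishing holds over $k_0$.

Let $j\colon\mu_{\tilde n}\to\tilde G$ be a homomorphism. The twist of $Y$ over $\bar\Q(x)$ by $j\circ\kappa_x$ has a rational point, by Tsen's theorem and Proposition \ref{proptower}. In other words, there is a $j$-equivariant morphism $c_j\colon\gm\to\bar Y$. The pull-back of $b$ to $(\gm\times H)_{\bar\Q}/\mu_{\tilde n}$ is zero, this scheme being affine of dimension $1$. Choose a finite Galois extension $E_0/k_0$ over which all the $c_j$ are defined and all these pull-backs vanish.

Finally, choose a finite set $S_0$ of primes, containing $\ell$ and the primes ramified in $E_0$. We take it so large that $Y$ has a smooth projective $G$-equivariant model with geometrically connected fibres away from $S_0$, over which $H$ extends as a finite \'etale scheme and $b$ extends. By the Weil bounds, we may also assume that every twist of a fibre of this model over a finite field has a rational point. For $k\supset k_0$, take $E=E_0k$, and let $S$ be the set of places above $S_0$.

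\paragraph*{Step 3: there is no Brauer--Manin obstruction on $Y_\phi$.}
Let $(K,\tilde\phi)$ be admissible. Pulling back $b$ gives a class $b_{\tilde\phi}\in H^2(Y_\phi\times H_\phi,\mu_e)$. For $h\in H_\phi(K)$, let $b_h$ be its restriction to $Y_\phi\times\{h\}$.

The group $\Br K$ is divisible. So every $\ell$-primary element of $\Br Y_\phi/\Br K$ has a representative killed by $e$, which lifts to $H^2(Y_\phi,\mu_e)$. The geometric class of this lift is a point $h\in H_\phi(K)$. As $H^1(\bar Y,\mu_e)=0$, the lift differs from $b_h$ by a constant class. Hence the $b_h$ give the whole $\ell$-primary part of $\Br Y_\phi/\Br K$.

For each place $w$ of $K$ there is a point $y_w\in Y_\phi(K_w)$ at which all the $b_h$ vanish. We go through the cases of Definition \ref{admissible}.
\begin{itemize}
\item[(a)] The variety $Y_\phi$ has a smooth model over $\mathcal O_w$ to which the $b_h$ extend. This model has a section, by Hensel's lemma, and $H^2(\mathcal O_w,\mu_e)=0$.
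\item[(b)] Trivialize $\tilde\phi$ over $K_w$ and take $y_w=y_0$.
\item[(c)] Write $\tilde\phi_w=j\circ\kappa_a$. The twist of $\gm$ by $\kappa_a$ has a $K_w$-point. Take its image under the twist of $c_j$.
\end{itemize}

The point $y_0$, over the splitting field of $\phi$, gives a zero-cycle $y'$ on $Y_\phi$ of $\ell$-power degree. Choose integers $a,a'$ such that $a+a'\deg y'=1$ and such that $a$ kills the prime-to-$\ell$ part of the finite group $\Br Y_\phi/\Br K$. The local cycles $ay_w+a'y'$ have degree $1$ and form a family orthogonal to $\Br Y_\phi$. By Proposition \ref{proptower}, the variety $Y_\phi$ has a zero-cycle of degree $1$.

We may move this cycle into $(T\times_V\SL_r)_\phi$. If $K'$ is the residue field of a point of its support, Corollary \ref{tower} gives $[\phi]=[1]$ over $K'$. Hence $[K':K]$ kills $[\phi]-[1]$. These degrees have greatest common divisor $1$, so $[\phi]=[1]$.
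\end{proof}

\subsection{Cancelling bad localizations}\label{cancel}

In this subsection and the next we fix $G$ of order $n$, a number field $k\supset\mu_{n^2}$, and $(E,S)$ as in Definition \ref{admissible}. Let $I_v$ be the quotient of $Z_G(k_v)$ by the subgroup generated by the admissible pairs. It is free on the non-admissible pairs. Localization defines the \emph{type} homomorphism
\[t\colon Z_G(k)\longrightarrow I=\bigoplus_vI_v.\]

\begin{pro}\label{propcancel}
If $z\in Z_G(k)$ satisfies $t(z)=0$, then $z$ is congruent modulo $R_G(k)$ to a linear combination of admissible pairs.
\end{pro}

\begin{proof}
Write $z=\sum\epsilon_i(K_i,\phi_i)$ with $\epsilon_i=\pm1$. Let $S_1$ be a non-empty finite set of places of $k$ outside which all localizations of these pairs are admissible. By hypothesis, the non-admissible localizations over each $v\in S_1$ can be matched two by two, so that matched pairs are isomorphic and have opposite signs.

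\paragraph*{Step 1: a curve on which matched points are close.}
Let $W$ be the sum of three copies of the regular representation. Embed $\PP(W)/G$ in a projective space, and let $U\subset\PP(W)/G$ be the quotient of the free locus. It is smooth, it carries a $G$-torsor $\Phi$, and its complement has codimension at least $2$. Consider the family of smooth projective curves in $U$ cut out by $\dim U-1$ forms of a large degree $d$. These curves and their preimages in $\PP(W)$ are geometrically connected. Let $\mathcal J$ be the relative Jacobian of the family. Multiplication by $n$ is \'etale on $\mathcal J$, so $n\mathcal J(K)$ is open in $\mathcal J(K)$ for every local field $K$.

Let $v\in S_1$. Choose distinct closed points of $U_{k_v}$, one realizing each admissible localization of the $(K_i,\phi_i)$ and one realizing each matched couple. By Bertini's theorem they lie on a curve $C_v$ of the family, if $d$ is large. We take the same $d\ge\sum[K_i:k]$ for all $v\in S_1$. If $p$ is the point of a matched couple, with residue field $K$, add a second point $p'\in C_v(K)$ very close to $p$. It defines the same pair as $p$, and $p-p'\in n\mathcal J(K)$.

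The twists $\PP(W)_{\phi_i}$ are projective spaces, and so satisfy weak approximation. We thus find distinct closed points $P_i$ of $U$, realizing the pairs $(K_i,\phi_i)$, whose localizations at $S_1$ are arbitrarily close to the chosen points. These points impose independent conditions on forms of degree $d$, so the space of forms vanishing on them varies continuously with them. By weak approximation in that space, there is a curve $C$ of the family over $k$, passing through the $P_i$ and arbitrarily close to each $C_v$.

Put $D=\sum\epsilon_iP_i$, so that $\Phi(D)=z$. By the openness of $n\mathcal J(K)$, the difference of two matched points lies in $n\Pic C_K$; note that $C$ has a $K$-point. Taking norms to $k_v$, we obtain the following, which is trivially true for $v\notin S_1$: \emph{for every place $v$, the divisor $D$ is congruent modulo $n\Pic C_{k_v}$ to a divisor $A_v$ supported on admissible points.}

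\paragraph*{Step 2: moving $D$.}
We may take the coefficients of $A_v$ non-negative. Replacing a multiple point by distinct nearby points with the same residue field, we may also take $A_v$ reduced. Write $D\sim A_v+nB_v$.

Let $\pi\colon\tilde C\to C$ be the \'etale covering of degree $n$ defined by $\Phi$. If $B$ is a divisor of large degree on $C$, over $k$ or over $k_v$, then $\pi^*B$ is very ample. A general member $\tilde B$ of $|\pi^*B|$ is reduced and contains no two geometric points of the same $G$-orbit. Then $\pi_*\tilde B\sim nB$ is reduced, avoids any given finite set, and $\Phi$ is trivial at each of its points.

Let $\Sigma\supset S$ be a finite set of places outside which $\pi$ extends to a $G$-torsor over a proper model of $C$. Let $B$ be a divisor on $C$ of large degree. For $v\in\Sigma$, apply the preceding remark to $B_v+B$. It shows that $|D+nB|$ has a reduced member over $k_v$ supported on admissible points. By weak approximation and Krasner's lemma, some $D^+\in|D+nB|$ defined over $k$ has the same property at every $v\in\Sigma$. Outside $\Sigma$, its points satisfy (a). There is also $D^-\in|nB|$ at whose points $\Phi$ is trivial. Then $z\equiv\Phi(D^+)-\Phi(D^-)$ modulo $R_G(k)$.
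\end{proof}

\subsection{A reciprocity law}\label{recip}

Let $R\subset I$ be the direct sum of the images of the groups $R_G(k_v)$. It contains $t(R_G(k))$. By \eqref{abelian}, it contains every local pair with abelian image.

\begin{pro}\label{proprecip}
If $z\in Z_G(k)$ satisfies $t(z)\in R$, then $t(z)\in t(R_G(k))$.
\end{pro}

Put $Q=I/t(R_G(k))$. We shall find generators for the image of $R$ in $Q$, and then enough relations between them.

\subsubsection{Generators}

Let $(C,M,\Phi)$ be a cover over a finite extension $k'$ of $k$, with $C$ geometrically connected. For $m\in M$, let $L_m$ be the compositum of $E$ and of the residue field of $\tilde m$, and put $A_m=\Gal(L_m/k'(m))$. Consider families $(f_w)$, indexed by the places of $k'$, where $f_w$ is a rational function on $C_{k'_w}$ invertible along $M$ and almost all $f_w$ are equal to $1$. On the group of such families we have two homomorphisms:
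\[\delta(f_w)=\sum_w\Phi(\dv f_w)\in Q,\qquad\rho=(\rho_m)_{m\in M},\]
where $\rho_m(f_w)\in A_m^{\ab}$ is the Artin symbol of the id\`ele $(f_w(m))_w$ of $k'(m)$.

\begin{lem}\label{salberger}
We have $\ker\rho\subset\ker\delta$.
\end{lem}

\begin{proof}
Let $(f_w)\in\ker\rho$. By Bertini's theorem, each $f_w$ is a product of functions $h$, invertible along $M$, whose zeros and poles are simple. Replacing $h$ by $(h+\varepsilon)/(1+\varepsilon h)$ with $\varepsilon$ small changes neither $\delta$ nor $\rho$, and allows us to make the divisors of the factors disjoint. So we may assume that the zeros and poles of each $f_w$ are simple.

Choose a closed point $P\notin M$. Let $\Sigma$ be a finite set of places of $k'$, containing those above $S$ and those where $f_w\ne1$, and let $\mathcal O$ be the ring of $\Sigma$-integers. We take $\Sigma$ so large that $\tilde C\to C$ extends to a $G$-equivariant finite morphism $\tilde{\mathcal C}\to\mathcal C$ of smooth projective $\mathcal O$-curves, which is a torsor outside the closure $\mathcal M$ of $M$. We also require that $\mathcal M$ and its reduced preimage be \'etale over $\mathcal O$, and that the closure of $P$ avoid $\mathcal M$. Put $\mathcal L=\mathcal O_{\mathcal C}(dP)$ with $d$ large. Then $H^0(\mathcal C,\mathcal L)\to H^0(\mathcal M,\mathcal O_{\mathcal M})$ is surjective. By Bertini's theorem we can write, for $w\in\Sigma$,
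\[f_w=s_{0,w}/s_{1,w},\]
where $s_{0,w},s_{1,w}$ are sections of $\mathcal L$ over $k'_w$ with reduced divisors and $s_{1,w}|_M=1$.

Fix $m\in M$, and take a ray class field of $k'(m)$ of large modulus supported above $\Sigma$. The Artin symbol of $(f_w(m))_w^{-1}$ in this field is trivial on its intersection with $L_m$. By Chebotarev's theorem, it is the Frobenius element of a place $u_m$, not above $\Sigma$, which splits completely in $L_m$. Hence there is $x_m\in k'(m)^*$, arbitrarily close to $f_w(m)$ for $w\in\Sigma$, whose divisor outside $\Sigma$ is $u_m$.

The ring $\mathcal O$ is dense in $\prod_{w\in\Sigma}k'_w$. So there are $s_0,s_1\in H^0(\mathcal C,\mathcal L)$, arbitrarily close to the $s_{0,w}$ and $s_{1,w}$, with $s_0|_{\mathcal M}=(x_m)_m$ and $s_1|_{\mathcal M}=1$. Put $f=s_0/s_1$. For $w\in\Sigma$, Krasner's lemma shows that the localization of $\Phi(\dv f)$ at $w$ is $\Phi(\dv f_w)$.

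Let now $w\notin\Sigma$, and consider a zero of $s_0$ or $s_1$ on $C_{k'_w}$, with residue field $K$. If it does not specialize into $\mathcal M$, its torsor is unramified. Otherwise it specializes to some $u_m$. Then $E$ embeds in $K$, and $\Gamma_K$ fixes the points of $\tilde{\mathcal C}$ above $u_m$. The torsor thus has image in the stabilizer of such a point, which is cyclic. In both cases the pair is admissible. Therefore $\sum_w\Phi(\dv f_w)=t(\Phi(\dv f))$ in $I$.
\end{proof}

Put $\Delta=\Gal(E/k)^{\ab}$. Let $v\notin S$, let $K/k_v$ be finite, and let $\nu\colon\Gamma_K\to\Z/n$ be the unramified character sending Frobenius to $1$. For commuting $\tau,\sigma\in G$ and $\gamma\in\Delta$, we say that $(K,\phi)$ has \emph{shape} $(\tau,\sigma,\gamma)$ if $\phi=\tau^{\kappa_\pi}\sigma^\nu$ for some uniformizer $\pi$, and the Frobenius element of $K$ maps to $\gamma$. Every such triple occurs, by Chebotarev's theorem. The notion is unchanged if $(\tau,\sigma)$ is conjugated. It is also unchanged if $\sigma$ is multiplied by a power of $\tau$, as one sees by changing $\pi$.

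\begin{lem}\label{shape}
Two pairs of the same shape have the same class in $Q$.
\end{lem}

\begin{proof}
Let $K_1,K_2$ be their fields and $\pi_1,\pi_2$ the uniformizers. By Krasner's lemma and weak approximation, there is a finite extension $k'/k$ having distinct places $w_1,w_2$ with completions $K_1,K_2$, and totally ramified at some other place outside $S$. It is linearly disjoint from $E$. Choose $a\in k'^*$ with $\kappa_a=\nu$ at $w_1$ and $w_2$. Consider the cover
\begin{equation}\label{kummercover}
C=\PP^1,\qquad M=\{0,\infty\},\qquad\Phi=\tau^{\kappa_x}\sigma^{\kappa_a}
\end{equation}
over $k'$. Put $f_{w_1}=(x-\pi_1)/(x-1)$, $f_{w_2}=(x-1)/(x-\pi_2)$, and $f_w=1$ elsewhere. Then $\delta(f_w)$ is the difference of the two pairs. We have $f_w(\infty)=1$, and $\rho_0(f_w)$ is the quotient of the Frobenius elements at $w_1$ and $w_2$. Now $L_0\subset Ek'(a^{1/n})$, and the abelianized Galois group of this field over $k'$ embeds in $\Z/n\times\Delta$, where the two Frobenius elements agree. We conclude by Lemma \ref{salberger}.
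\end{proof}

We write $\theta(\tau,\sigma,\gamma)\in Q$ for this common class.

\begin{lem}\label{formula}
For every cover $(C,M,\Phi)$ over $k'$ as above and every $m\in M$, the map
\[\theta_m\colon A_m\to Q,\qquad g\mapsto\theta(\tau_m,\sigma_m(g),g|_E)\]
is a homomorphism, and $\delta=\sum_m\theta_m\circ\rho_m$.
\end{lem}

\begin{proof}
Let $g\in A_m$. Choose a place $u$ of $k'(m)$ with Frobenius element $g$, of degree $1$ over a place $w$ of $k'$ at which the cover has good reduction in the sense of the proof of Lemma \ref{salberger}. Let $x$ be a local equation of $\mathcal M$ at $u$. By Abhyankar's lemma, after multiplying $x$ by a constant unit, the restriction of $\Phi$ to $\mathcal O_w[[x]][1/x]$ is $\tau_m^{\kappa_x}\sigma_m(g)^\nu$.

Let $P$ be the $\mathcal O_w$-point at which $x$ equals a uniformizer. Let $f_w$ generate the ideal of $P$ in the semilocal ring of $\mathcal C_{\mathcal O_w}$ at the closed points of $\mathcal M_{\mathcal O_w}$, and take the function $1$ at the other places. The other zeros and poles of $f_w$ satisfy (a), so $\delta(f_w)=\theta_m(g)$. The restriction of $f_w$ to $\mathcal M_{\mathcal O_w}$ is a uniformizer at $u$ and a unit elsewhere, so $\rho(f_w)$ is the image of $g$.

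Thus $\rho$ is surjective. By Lemma \ref{salberger}, $\delta$ factors through a homomorphism on $\prod_mA_m^{\ab}$, which we have just computed on each factor.
\end{proof}

Apply this to the cover \eqref{kummercover} over $k$, with $a$ such that $\Gal(E(a^{1/n})/k)=\Z/n\times\Gal(E/k)$. We find that
\begin{equation}\label{additive}
(j,\gamma)\mapsto\theta(\tau,\sigma^j,\gamma)\quad\text{is a homomorphism }\Z\times\Delta\to Q.
\end{equation}

\begin{lem}\label{generators}
Every element of the image of $R$ in $Q$ can be written
\begin{equation}\label{sum}
\sum_i\theta(\tau_i,\sigma_i,1)+\sum_j\theta(\tau'_j,1,\gamma_j).
\end{equation}
\end{lem}

\begin{proof}
Consider a generator $\Phi(\dv f)$ of $R_G(k_v)$. Let $K$ be the field of constants of its curve, and $k_1\supset k$ a number field dense in $K$. The cover and the function descend to a smooth finitely generated $k_1$-subalgebra of $K$, over which the zeros and poles of $f$ form finite \'etale schemes disjoint from the branch locus. The tautological $K$-point of this algebra can be approximated by $K$-points algebraic over $k_1$. By Krasner's lemma, we may thus assume that the cover is defined over a number field $k'$ having $K$ as a completion. The class of $\Phi(\dv f)$ is then in the image of $\delta$. We conclude by Lemma \ref{formula} and \eqref{additive}.
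\end{proof}

\subsubsection{Relations}

\begin{lem}\label{invariants}
If the element \eqref{sum} is the class of $t(z)$ for some $z\in Z_G(k)$, then $\sum\tau_i\wedge\sigma_i=0$ in $H_2(G,\Z)$ and $\sum\tau_j'\otimes\gamma_j=0$ in $G^{\ab}\otimes\Delta$.
\end{lem}

\begin{proof}
Let $\beta\in H^2(G,\Z/n)$. Let $\xi\colon G\to\Z/d$ and $\chi\colon\Delta\to\Z/d$ be characters, with $d\mid n$. To a local pair $(K,\phi)$ attach the elements $\inv_K(\phi^*\beta)$ and $\inv_K(\phi^*\xi\cup\chi)$ of $\Q/\Z$. Both vanish on admissible pairs. For the first this follows from \eqref{kunneth}. For the second, either both characters are unramified or one of them is trivial. We obtain homomorphisms $I\to\Q/\Z$, which vanish on $t(Z_G(k))$ by the global reciprocity law.

On a pair of shape $(\tau,\sigma,\gamma)$ their values are, up to universal signs, $\beta(\tau\wedge\sigma)/n$ and $\xi(\tau)\chi(\gamma)/d$; the first is computed by \eqref{kunneth}. These characters separate the elements of $H_2(G,\Z)$ and of $G^{\ab}\otimes\Delta$.
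\end{proof}

Take any cover over $k'$, and a place $w$ of $k'$ unramified in all the $L_m$. Apply Lemma \ref{formula} to the family in which $f_w$ is a constant uniformizer and the other functions are $1$. Its divisor is zero, so
\begin{equation}\label{vertical}
\sum_{m\in M}\ \sum_{u\mid w}\theta_m(\mathrm{Frob}_u)=0,
\end{equation}
where $u$ runs through the places of $k'(m)$ above $w$.

\begin{lem}\label{relations}
\emph{(i)} If $\sum\tau_i\wedge\sigma_i=0$ in $H_2(G,\Z)$, then $\sum\theta(\tau_i,\sigma_i,1)=0$.

\emph{(ii)} The map $(\tau,\gamma)\mapsto\theta(\tau,1,\gamma)$ induces a homomorphism $G^{\ab}\otimes\Delta\to Q$.
\end{lem}

\begin{proof}
For (i), apply \eqref{vertical} to the cover and the place given by Proposition \ref{propfibred}, with base field $E$. The additional terms have the form $\theta(\tau,1,1)$, and vanish by \eqref{additive}.

For (ii), additivity in $\gamma$ is part of \eqref{additive}, and $\theta(1,1,\gamma)=0$. It remains to show that $\sum_{i=1}^3\theta(\tau_i,1,\gamma)=0$ whenever $\tau_1\tau_2\tau_3=1$. Take the cover given by Proposition \ref{propwood} with $c=|\Delta|$. Since $k'$ is linearly disjoint from $E$, it has a place $w$, unramified in the $L_m$, whose Frobenius element maps to $\gamma$. Using \eqref{additive}, the relation \eqref{vertical} becomes
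\[\sum_{m,u}\theta\bigl(\tau_m,\sigma_m(\mathrm{Frob}_u),1\bigr)+\sum_m[k'(m):k']\,\theta(\tau_m,1,\gamma)=0.\]
The first sum is zero, by Lemma \ref{invariants} (with $z=0$) and (i). The second is $\sum_i\theta(\tau_i,1,\gamma)$, because $|\Delta|$ kills every $\theta(\tau,1,\gamma)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proprecip}]
By Lemma \ref{generators}, the class of $t(z)$ in $Q$ has the form \eqref{sum}. By Lemmas \ref{invariants} and \ref{relations}, each of its two sums is zero.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}\label{end}

Suppose first that $G$ is an $\ell$-group. Take $\tilde G$ and $N$ from Proposition \ref{propdeep}, with $|\tilde G|^2$ dividing $N$. Let $k\supset\mu_N$, and take the corresponding $(E,S)$. Factor the surjection into central extensions with kernel of order $\ell$:
\[\tilde G=G_s\to\cdots\to G_1\to G_0=G.\]
Propositions \ref{proprecip} and \ref{propcancel} apply to each $G_i$. Together they give:
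\begin{itemize}
\item[$(*)$] an element of $Z_{G_i}(k)$ whose type lies in the subgroup $R$ attached to $G_i$ is congruent, modulo $R_{G_i}(k)$, to a combination of admissible pairs.
\end{itemize}

Let $z\in Z_G(k)$ represent a class of degree $0$ which vanishes at every $v\mid\ell$. Then $t(z)\in R$. At the places dividing $\ell$ this is Lemma \ref{presentation}, and at the others all local torsors have abelian image. We show by induction on $i$ that the class of $z$ is the image of a combination of admissible pairs for $G_i$. For $i=0$ this is $(*)$.

Let $(K,\phi)$ be an admissible pair for $G_i$, with $i<s$. Each $\phi_w$ has cyclic image, so by Kummer theory it has a lift to $G_{i+1}$ with cyclic image. The obstruction to lifting $\phi$ lies in $H^2(K,\Z/\ell)\subset\Br K$ and is everywhere locally trivial. Hence $\phi$ has a lift $\phi'$. Twisting by a Kummer character and using weak approximation, we may assume that $\phi'_w$ has cyclic image for $w\mid\ell$. At the other places its image is abelian. So $t(K,\phi')\in R$, and $(*)$ for $G_{i+1}$ completes the induction, since $R_{G_{i+1}}(k)$ maps to $R_G(k)$.

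For $i=s$, Proposition \ref{propdeep} shows that the class of $z$ is a multiple of $[1]$. It has degree $0$, so it is zero.\\

Let finally $G$ be an arbitrary finite group. For each prime $\ell$ dividing $|G|$, choose a Sylow subgroup $G_\ell$, and let $N$ be the product of the integers attached to the $G_\ell$. To a $G$-torsor $P$ attach the $G_\ell$-torsor $P\to P/G_\ell$. This defines a transfer $Z_G(L)\to Z_{G_\ell}(L)$, compatible with extension of scalars. It maps $R_G(L)$ into $R_{G_\ell}(L)$, as one sees by replacing $C$ with the components of $\tilde C/G_\ell$. On Chow groups, its composite with the map induced by $G_\ell\subset G$ is multiplication by $[G:G_\ell]$. By the case of $\ell$-groups, a class in $A_0(X_{G,k})$ which vanishes at the places dividing $|G|$ is thus killed by every index $[G:G_\ell]$. These indices have greatest common divisor $1$. \qed

\section{Applications}\label{appli}

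\subsection{The Chow group and the unramified Brauer group}

The Bogomolov multiplier $B_0(G)$ is the group of characters of $H_2(G,\Z)$ which vanish on all the classes $\tau\wedge\sigma$. It is the Brauer group of $X_G$ over $\bar\Q$, by \cite{Bog}.

\begin{thm}\label{sequence}
Let $G$ be a finite group. There is an integer $N$, dividing a power of $|G|$, such that for every number field $k\supset\mu_N$ the sequence
\[0\to A_0(X_{G,k})\to\bigoplus_{v\mid\,|G|}A_0(X_{G,k_v})\to\Hom(B_0(G),\Q/\Z)\to0\]
is exact, the last map being the Brauer--Manin pairing.
\end{thm}

\begin{proof}
Take for $N$ a multiple of $n^2$ and of the integer of Theorem \ref{main}. That theorem gives exactness on the left.

The algebraic part of $\Br X_{G,k}/\Br k$ vanishes because $\mu_n\subset k$, by \cite[\S5.1]{LA14}. Conversely, an element of $B_0(G)$ lifts to $H^2(G,\Z/n)$ and so defines a Brauer class on $V_k$. Over a field $L((x))$ with $L\supset k$, every torsor has the form $\tau^{\kappa_x}\psi$ with $\psi$ defined over $L$. Formula \eqref{kunneth} then shows that this class is unramified. Thus $\Br X_{G,k}/\Br k=B_0(G)$.

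The group $A_0$ vanishes at the complex places, and at the places not dividing $n$ by \eqref{abelian}. Exactness in the middle is therefore the theorem of Harpaz and Wittenberg \cite[Th\'eor\`eme A]{HW20}: on a smooth compactification of a homogeneous space, a family of local classes orthogonal to the Brauer group comes from a global class.

For surjectivity we use the local flexibility lemma of Linh and Wang \cite[\S3.1]{LW}. It says that if $P$ is a $p$-group, and $K$ is a $p$-adic field of large enough degree containing enough $p$-power roots of unity, then every character of $H^2(P,\Q/\Z)$ is obtained by evaluation at a $P$-torsor over $K$. After enlarging $N$, this applies to a Sylow subgroup $P=G_p$ and to $K=k_v$ with $v\mid p$. We conclude since the $p$-primary part of $B_0(G)$ embeds in $H^2(G_p,\Q/\Z)$.
\end{proof}

\begin{cor}
Let $k\supset\mu_N$ be as above. Two $G$-torsors over $k$ which are isomorphic at the places dividing $|G|$ define rationally equivalent points of $X_{G,k}$. A torsor whose decomposition groups at these places are abelian, for instance a tamely ramified one, is rationally equivalent to the trivial torsor.
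\end{cor}

\begin{proof}
This follows from Theorem \ref{main} and \eqref{abelian}. Tame decomposition groups are abelian because $\mu_n\subset k$.
\end{proof}

\subsection{Arbitrary stabilizers}

\begin{cor}
Let $X$ be a smooth projective compactification of a homogeneous space of $\SL_r$, with arbitrary stabilizers, over a number field $k$. There is a finite extension $k_1/k$ such that $\CH_0(X_K)\to\prod_w\CH_0(X_{K_w})$ is injective for every finite extension $K/k_1$.
\end{cor}

\begin{proof}
Over $\bar k$ the homogeneous space is $H\backslash\SL_r$. By \cite[Theorem 1.1]{CGR}, there is a finite subgroup $G\subset H$ such that $H^1(L,G)\to H^1(L,H)$ is surjective for every field $L\supset\bar k$. Hence $G\backslash\SL_r\to H\backslash\SL_r$ has a rational section. Moreover $G\backslash\SL_r$ is stably birational to $X_G$, by the no-name lemma. Choose $k_1$ over which all these data are defined, and containing $\mu_N$. On smooth projective varieties, $\CH_0$ is functorial for rational maps and is a stable birational invariant. So $\CH_0(X_L)$ is a direct summand of $\CH_0(X_{G,L})$, functorially in $L\supset k_1$. We conclude by Theorem \ref{main}.
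\end{proof}

\appendix

\section{Towers of Severi--Brauer varieties}

A smooth projective variety over a number field \emph{satisfies} $(\mathrm E_1)$ if it has a zero-cycle of degree $1$ as soon as it has a family of local zero-cycles of degree $1$, at all places including the infinite ones, orthogonal to its Brauer group. This is a birational property. We use the fibration theorem of Harpaz and Wittenberg \cite[\S8]{HW16}: if $Y\to\PP^d$ is dominant with rationally connected generic fibre, and the fibres above the closed points of a dense open set satisfy $(\mathrm E_1)$, then so does $Y$.

\begin{pro}\label{proptower}
Let $Y$ be a smooth projective tower over a field $K$. Then $Y$ is rationally connected. If $\cd_\ell K\le1$, then $Y(K)\neq\emptyset$. If $K$ is a number field, then $Y$ satisfies $(\mathrm E_1)$.
\end{pro}

\begin{proof}
We use induction on the number of steps. Let $Y_1=R_{K'/K}B$ be the first step. After a birational modification there is a morphism $Y\to Y_1$ whose fibres above a dense open set are smooth projective towers with one step fewer. The first assertion then follows from \cite{GHS}.

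If $\cd_\ell K\le1$, then $B$ is split. So $Y_1$ is rational, and we apply the induction hypothesis to a fibre above a rational point.

If $K$ is a number field and $Y$ has local zero-cycles of degree $1$, then $B$ is split everywhere locally, hence split. So $Y_1$ is again rational, and the fibration theorem applies.
\end{proof}

\section{Some results on branched covers}

Here $G$ is any finite group, of order $n$. We use Hilbert's irreducibility theorem in the following form: a connected finite \'etale covering of a smooth variety over a number field has connected fibre above some closed point.

\begin{pro}\label{propfibred}
Let $k\supset\mu_n$ be a number field. Let $(\tau_i,\sigma_i)$ be finitely many commuting pairs in $G$ with $\sum\tau_i\wedge\sigma_i=0$. There exist a finite extension $k'/k$, a cover $(C,M,\Phi)$ over $k'$ with $C$ geometrically connected, and a place $w$ of $k'$ unramified in the residue fields of the $\tilde m$, with the following property. The list of the $(\tau_m,\sigma_m(\mathrm{Frob}_u))$, for $m\in M$ and $u$ a place of $k'(m)$ above $w$, consists of the $(\tau_i,\sigma_i)$ and of pairs of the form $(\tau,1)$. Here pairs are taken up to conjugation, and their second entry modulo the first.
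\end{pro}

\begin{proof}
The hypothesis is unchanged if all the $\tau_i$, or all the $\sigma_i$, are inverted. So we may ignore global conventions of orientation.

\paragraph*{Step 1: a surface bundle.}
The oriented bordism group $\Omega_2(BG)$ is $H_2(G,\Z)$. There is thus a compact connected oriented $3$-manifold with a $G$-torsor, whose boundary consists of tori with oriented bases of loops $(a_i,b_i)$ of monodromy $(\tau_i,\sigma_i)$. Fill in the tori so that the $a_i$ bound discs. We obtain a closed manifold $\mathcal N$ and a $G$-torsor on the complement of an oriented link $\Lambda$, with meridians $a_i$ and longitudes $b_i$.

By Alexander \cite{Al1}, $\mathcal N$ is a covering of $S^3$ branched along a link. After a small isotopy, $\Lambda$ embeds in $S^3$ away from the branch link. The union of these two links can be put in the form of a closed braid around an axis, compatibly with the orientation of $\Lambda$ \cite{Al2}. Pulling back the half-planes bounded by the axis gives an open book decomposition of $\mathcal N$. Its binding is disjoint from $\Lambda$, and its pages are connected and positively transverse to $\Lambda$.

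Remove a thin neighbourhood of the binding, and collapse each boundary circle of each page to a point. The result is a bundle of closed connected oriented surfaces, of some genus $g$, over the circle. It carries a $G$-torsor on the complement of a multisection, made of $\Lambda$ and of one section for each component of the binding. Each of these sections has a longitude of trivial monodromy, namely the meridian of the binding. Parallel copies of such a meridian give $2g+3$ further disjoint sections, along which the torsor is defined and trivial.

\paragraph*{Step 2: from the monodromy to a Frobenius element.}
Let $d$ be the degree of the multisection. Let $\mathcal H$ be the moduli space, over $k$, of the following data: a curve of genus $g$; $2g+3$ ordered distinct points; a reduced divisor of degree $d$ avoiding them; and a $G$-torsor on the complement of the divisor, trivialized at the first point. These data have no automorphisms, so $\mathcal H$ is a fine moduli space, finite \'etale over $\mathcal M_{g,2g+3+d}/\mathfrak S_d$. Choosing complex structures continuously on the fibres of our bundle gives a loop in $\mathcal H(\C)$.

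Let $\tilde{\mathcal M}\to\mathcal H$ be the reduced preimage of the divisor in the universal branched covering. It is finite \'etale, with an action of $G$. The monodromy of the loop is a $G$-equivariant permutation $\varphi$ of one of its fibres $\tilde M$. A cycle of $\varphi$ on $\tilde M/G$, of length $j$, gives a pair $(\tau,\sigma)$: choose $\tilde m$ above the cycle, let $\tau$ be the canonical generator of its stabilizer, and write $\varphi^j\tilde m=\tilde m\sigma$. The cycles are the components of the multisection, and $(\tau,\sigma)$ is the monodromy of a meridian and a longitude. These pairs are thus the $(\tau_i,\sigma_i)$ and pairs $(\tau,1)$.

Apply Hilbert's theorem to the Galois closure of $\tilde{\mathcal M}$ over the component of $\mathcal H$ containing the loop. It gives a closed point, with residue field $k'$, such that the image of $\Gamma_{k'}$ in the permutation group of $\tilde M$ contains $\varphi$. By Chebotarev's theorem, $\varphi$ is a Frobenius element at some unramified place $w$ of $k'$. Its cycles on $\tilde M/G$ are then the places $u$ of the statement.
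\end{proof}

\begin{pro}\label{propwood}
Let $k\supset\mu_{n^2}$ be a number field, $E/k$ a finite extension and $c\ge1$ an integer. Let $\tau_1\tau_2\tau_3=1$ in $G$. There exist a finite extension $k'/k$, linearly disjoint from $E$, and a cover of $\PP^1_{k'}$ with the following property. For every non-trivial conjugacy class of $G$, the number of geometric branch points whose canonical generator lies in this class is congruent modulo $c$ to the number of $\tau_i$ in it.
\end{pro}

\begin{proof}
Consider the tuple formed by the non-trivial $\tau_i$, followed by each non-trivial element of $G$ repeated $j$ times, where $j$ is a large multiple of $cn$. It generates $G$ and has product $1$. By Riemann's existence theorem, it defines a geometric component of the Hurwitz space of connected $G$-covers of $\PP^1$ which are unramified and marked above $\infty$. This is a fine moduli space.

By the theorem of Conway--Parker, Fried--V\"olklein and Ellenberg--Venkatesh--Westerland, in the form proved by Wood \cite{Wood}, the components in which every non-trivial conjugacy class occurs often enough are determined by their lifting invariant. Moreover, the Galois group acts on these invariants through the cyclotomic character modulo $n^2$. Our component is therefore a geometrically connected $k$-variety. Hilbert's theorem, applied to its base change to $E$, gives a closed point whose residue field is linearly disjoint from $E$.
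\end{proof}

\end{document}
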